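\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand\z{\mathbb{Z}}
\newcommand\q{\mathbb{Q}}
\newcommand\et{\mathrm{et}}
\newcommand\sgn{\mathrm{sgn}}
\newcommand\oo{\mathcal{O}}
\newcommand\ee{\mathcal{E}}
\newcommand\LL{\mathbf{L}}
\newcommand\bK{\mathbf{K}}
\newcommand\bN{\mathbf{N}}
\DeclareMathOperator\nrd{Nrd}
\DeclareMathOperator\prd{Prd}
\DeclareMathOperator\cd{cd}
\DeclareMathOperator\ind{ind}
\DeclareMathOperator\pf{pf}
\DeclareMathOperator\spin{Spin}

\begin{document}

\title{Unitary and spinor Whitehead groups in cohomological dimension three; the Kneser--Tits problem for groups of type $D$}
\author{Claude}
\date{Autonomous unpublished manuscript}
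\maketitle

\begin{abstract}
Let $F$ be a field of characteristic distinct from $2$ with $\cd_2F\le 3$. We prove that the reduced unitary Whitehead group of any algebra of period $2$ over a quadratic extension of $F$ is trivial. This is the period two case of the unitary form of Suslin's conjecture. We also prove that the Kneser--Tits problem has a positive answer for every isotropic simply connected absolutely almost simple $F$-group of type $D$. Neither statement restricts the index of the algebra.

For the proofs we let the duality act on the homotopy coniveau tower of the $K$-theory of the algebra. In weights at least $2$ the layers of this tower turn out to be independent of the algebra. The layer of weight $1$ is controlled by Witt groups, via the homotopy limit theorem. The method also describes the corresponding unitary Witt groups by a four-term exact sequence.
\end{abstract}

\tableofcontents

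\section*{Introduction}

For an isotropic simply connected absolutely almost simple group $G$ over a field $F$, the Kneser--Tits problem asks whether $G(F)$ is generated by the points of the unipotent radicals of parabolic subgroups. The corresponding quotient $W(F,G)$ is the Whitehead group of $G$; see \cite{gil} for a survey. Three families of classical groups can have $W(F,G)\neq 1$: special linear, special unitary, and spinor groups over a division algebra $D$. They lead to the groups $SK_1(D)$, $SK_1U(D)$, and $K_1\spin(D)$ studied by Platonov, Yanchevskii, and Monastyrnyi (see \cite{my} and \S17 of \cite{kmrt}).

Over fields of cohomological dimension at most $2$ all Whitehead groups vanish; the last case was recently settled in \cite{ces}. In dimension $4$ there are counterexamples. For fields of dimension $3$ Suslin \cite{sus91} conjectured that $SK_1(D)=1$, and the same is conjectured for $SK_1U(D)$ (see the introduction to \cite{pei}). The results in this direction that we have found in the literature restrict either the index or the field. Algebras of index $4$ were treated by Rost and Merkurjev \cite{mer99,mer00}. Soman \cite{som} considered henselian fields. Over function fields of $p$-adic curves, Bhaskhar \cite{bha} studied $SK_1$ for prime period, and Pei \cite{pei} treated $SK_1U$ for period $2$. The group $K_1\spin(D)$ is known to vanish if $\ind D\le 4$.

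The purpose of this paper is to treat the unitary and the spinor families over an arbitrary field $F$ with $\operatorname{char}F\ne 2$ and $\cd_2F\le 3$, and for an arbitrary index. We prove the following.

\begin{itemize}
\item If $D$ has period $2$ and carries a unitary involution with fixed field $F$, then $SK_1U(D)=1$ (Theorem \ref{tuni}).
\item If $D$ has center $F$ and carries a symplectic involution, then every $y\in F^*$ whose square is a reduced norm is a product of pfaffian norms. Hence $K_1\spin(D)=1$ (Theorem \ref{tspin}).
\item Consequently $W(F,G)=1$ for all $G$ of type $D$, and for those $G$ of type $A$ whose underlying algebra has period at most $2$ (Corollary \ref{ckt}).
\end{itemize}

So for groups of type $D$ the question is settled completely over these fields. For groups of type $A$ it is not: we prove nothing for algebras of period greater than $2$.

We work with the homotopy coniveau tower of $K(D)$, whose layers were computed by Kahn and Levine \cite{kl}. First we show that the layers of weight at least $2$ are the same as for the center. The idea of splitting the symbols in $[D]$ one at a time goes back to Suslin's theorem on reduced norms in dimension $2$ \cite{sus85}. It follows that the unknown part of the layer of weight $1$ lifts equivariantly to $K(D)$. If it were non-zero, it would give a class of odd degree in the Tate spectrum of $K(D)$. We exclude this by extending the homotopy limit theorem of \cite{hko} and \cite{bkso} to our algebras; this intermediate step includes the equality $SK_1(D)=1$. The two main theorems then come from classes of even degree, which the homotopy limit theorem realizes by hermitian forms. For the $K$-theory of fields, the relation between motivic towers and the homotopy limit problem was studied in \cite{rso}.

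The paper is organized as follows. In \S\ref{sprel} we fix notation and recall the results of \cite{kl}. In \S\ref{shigh} we study the layers of weight at least $2$. In \S\ref{shlp} we prove the version of the homotopy limit theorem that we need. The main theorems are proved in \S\ref{smain}. In \S\ref{skt} we apply them to algebraic groups and comment on the limits of the method.

\section{Preliminaries: Tate spectra, coniveau towers, and \'etale descent}\label{sprel}

In \S\ref{snot} we introduce notation. In \S\ref{stower} we recall the coniveau tower of an algebra and describe the action of an involution on it. In \S\ref{set} we recall some facts on \'etale hypercohomology.

\subsection{Notation and conventions}\label{snot}

All fields have characteristic distinct from $2$. The letters $F$ and $k$ always denote fields with $\cd_2\le 3$. Such fields are not formally real, so their Witt rings are killed by a power of $2$.

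For a division algebra $D$ with an involution $\tau$ we denote by $\Sigma(D)\subset D^*$ the subgroup generated by the non-zero symmetric elements. If $\tau$ is unitary, the center of $D$ is a quadratic extension $L/F$ whose non-trivial automorphism $\iota$ is induced by $\tau$. In this case
$$SK_1U(D)=\{a\in D^*:\ \nrd a\in F^*\}/\Sigma(D),$$
and $\Sigma(D)$ contains $[D^*,D^*]$. If $\tau$ is symplectic and the center is $F$, then
$$K_1\spin(D)=\{a\in D^*:\ \nrd a\in F^{*2}\}/\Sigma(D)[D^*,D^*].$$
In the latter case the pfaffian norm $\prd$ is the polynomial function on symmetric elements determined by $\prd^2=\nrd$ and $\prd(1)=1$. It satisfies $\prd(a\tau(a))=\nrd a$. See \S2 and \S17 of \cite{kmrt} for these facts.

All spectra, complexes, and motives are localized at $2$, and we omit this from the notation. Complexes are regarded as spectra, so that $\pi_n=H^{-n}$. We write $E_{\ge n}$ for the $n$-connective cover of $E$.

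Let $C_2$ be the group of order $2$. For a spectrum $E$ with a $C_2$-action there is a fibre sequence $E_h\to E^h\to E^t$ of homotopy orbits, homotopy fixed points, and the Tate spectrum. We denote the sign representation on $\z$ by $\sgn$.

\begin{lem}\label{ltate}
1. For a complex $P$ of $C_2$-modules the groups $\pi_nP^t=\hat H^{-n}(C_2,P)$ are $2$-periodic, and $(P\otimes\sgn)^t\simeq P^t[-1]$.

2. For an abelian group $M$, the group $\pi_n(M[i]\otimes \sgn)^t$ is the $2$-torsion subgroup of $M$ if $n-i$ is even, and it is $M/2$ if $n-i$ is odd.

3. Let $\dots\to E^{m+1}\to E^m$ be a tower of spectra with $C_2$-action. If each $E^j$ is $j$-connective and each $(E^j/E^{j+1})^t$ vanishes, then $(E^m)^t=0$.
\end{lem}
\begin{proof}
Assertions 1 and 2 are standard. For assertion 3 we write $E^m=\varprojlim E^m/E^j$. Fixed points commute with this limit. So do orbits, since they preserve connectivity.
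\end{proof}

\subsection{The coniveau tower of an algebra: reminder}\label{stower}

Let $A$ be a central simple algebra over a field $E$. Consider the closed subsets of the algebraic simplex $\Delta^n_E$ that meet every face in codimension at least $j$. Let $K^j_n$ be the $K$-theory spectrum of perfect complexes of $A\otimes\oo_{\Delta^n}$-modules supported on subsets of this kind. The realizations $K^{(j)}=|K^j_\bullet|$ form a tower with $K^{(0)}\simeq K(A)$. The spectrum $K^{(j)}$ is $j$-connective, since $K^j_n$ is connective and vanishes for $n<j$.

Let $z^j(E)$ be Bloch's cycle complex. We denote by $Z^j=z^j(E;A)$ its subcomplex consisting of those cycles $\sum n_xx$ for which $\ind A_{E(x)}$ divides $n_x$ for all $x$. Reduced rank identifies $K_0(A_{E(x)})$ with $(\ind A_{E(x)})\z$. So taking classes at points of codimension $j$ gives {\it cycle maps} $\pi_0(K^j_n/K^{j+1}_n)\to Z^j_n$.

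For a perfect $E$ we write $DM(E)$ for the unbounded category of effective Voevodsky motives, and $M(U)$ for the motive of a smooth $U$. The following results are proved in \cite{kl}. Assertion 3 relies on the Beilinson--Lichtenbaum conjecture at the prime $2$, which is a theorem of Voevodsky \cite{voe}.

\begin{pr}\label{pkl}
Let $E$ be perfect.

1. The cycle maps induce equivalences $K^{(j)}/K^{(j+1)}\simeq Z^j$.

2. There is a homotopy invariant subsheaf with transfers $\z_A\subset \z$ such that $R\Gamma(E',\z_A(j)[2j])\simeq z^j(E';A)$ for finitely generated extensions $E'/E$. This is compatible with the maps to $R\Gamma(E',\z(j)[2j])\simeq z^j(E')$.

3. Let $Q$ be a quaternion algebra, and let $C$ be its conic. There is a distinguished triangle $\z(1)[2]\to M(C)\to \z_Q\to\z(1)[3]$. The homology of $z^j(E)/z^j(E;Q)$ is concentrated in degree $j$ and embeds into $H^{j+2}(E,\z/2)$.
\end{pr}

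\begin{rema}\label{rperf}
1. The spectra $K^j_n$ and the groups $Z^j_n$ do not change under a purely inseparable extension of $E$. Indeed, both composites of pullback and pushforward along a finite extension of this sort act on homotopy groups by its degree, which is odd. Hence assertion 1 and the last sentence of assertion 3 are valid for any $E$.

2. We have $Z^0\simeq K_0(A)$, so $K^{(1)}\simeq K(A)_{\ge1}$ and $\pi_1Z^1=K_1(A)$. Also $z^1(E)\simeq E^*[1]$. Passing to a splitting field shows that the kernel of $\pi_1Z^1\to \pi_1z^1(E)$ is $SK_1(A)$ and that its image is $\nrd A^*$.
\end{rema}

Now assume that $A$ carries an involution. Let $\iota$ be the automorphism that it induces on $E$ (possibly the identity). We may use only $\iota$-stable supports in the definition of $K^j_n$. The duality $R\mathrm{Hom}(-,A\otimes \oo)$ preserves these supports and commutes with pullbacks. Hence $C_2$ acts on the tower.

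\begin{lem}\label{lequi}
The equivalence $K^{(j)}/K^{(j+1)}\simeq Z^j$ is equivariant if the generator of $C_2$ acts on $Z^j\subset z^j(E)$ by $(-1)^j\iota$.
\end{lem}
\begin{proof}
The source $K^j_n/K^{j+1}_n$ of the cycle map is connective and its target is discrete. So it suffices to check equivariance on $\pi_0$. Let $x$ be a point of codimension $j$. The algebra $A\otimes\oo_x$ is Azumaya over a regular local ring of dimension $j$. Hence the dual of its simple module is the simple module at $\iota(x)$, placed in cohomological degree $j$. Finally, the involution shows that $A$ has the same index at $x$ and at $\iota(x)$.
\end{proof}

\subsection{\'Etale hypercohomology}\label{set}

Let $P$ be a presheaf of connective spectra on finite \'etale $k$-algebras. We denote by $P^+$ its \'etale hypercohomology presheaf \cite{tho}, and by $\Phi(P)$ the fibre of $P\to P^+$. Both constructions are functorial and exact, and $P^+$ only depends on $P$ up to stalkwise equivalence. The stalk of $\Phi(P)$ is zero.

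There is a spectral sequence $H^p(k,\pi_qP(k^{sep}))\Rightarrow \pi_{q-p}P^+(k)$. It vanishes for $p>4$, since $\cd_2k\le3$. So $P^+(k)$ is $(j-4)$-connective whenever $P$ is $j$-connective.

We will use the Beilinson--Lichtenbaum conjecture in the following form \cite{voe,gl}. The map $H^n(k,\z(j))\to H^n_{\et}(k,\z(j))$ is bijective for $n\le j+1$. Its source vanishes for $n>j$, and it is $K_j^M(k)$ for $n=j$. For $n\ge j+2$ its target is $H^{n-1}(k,\q_2/\z_2(j))$.

\section{The layers of weight at least two}\label{shigh}

In this section $A$ is a central simple $k$-algebra of period at most $2$. In \S\ref{sneg} we prove that $Z^j$ does not depend on $A$ for $j\ge2$. In \S\ref{sdef} we deduce that $K^{(2)}$ is very close to its \'etale version.

\subsection{Negligible motives}\label{sneg}

For a perfect $k$ we call $P\in DM(k)$ {\it negligible} if $R\Gamma(k,P\otimes M(U)(j))=0$ for all smooth projective $U$ and all $j\ge 2$.

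\begin{lem}\label{lneg}
1. If $P$ is negligible, then so is $P\otimes P'$ for any $P'\in DM(k)$.

2. Let $U$ be connected, smooth, and projective of dimension $d$. If $R\Gamma(k(U),P(j+d))=0$, then $R\Gamma(k,P\otimes M(U)(j))=0$.

3. For a quaternion algebra $Q$ the motive $\z/\z_Q$ is negligible.
\end{lem}
\begin{proof}
1. The objects $P'$ with this property form a localizing subcategory, and it contains the motives of smooth projective varieties. These generate $DM(k)$, since the exponential characteristic is invertible in our coefficients \cite{bon}.

2. Poincar\'e duality and the cancellation theorem \cite{canc} give
$$R\Gamma(k,P\otimes M(U)(j))\simeq R\Gamma(U,P(j+d)[2d]).$$
The cohomology sheaves of $P(j+d)$ are homotopy invariant sheaves with transfers. Their Nisnevich and Zariski cohomology groups agree, and their sections over open subsets of $U$ inject into the generic stalk \cite{mvw}. So the right hand side vanishes.

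3. We have $\cd_2k(U)\le d+3<j+d+2$ for $j\ge2$. Hence the claim follows from assertion 2, Proposition \ref{pkl}(2,3), and Remark \ref{rperf}(1).
\end{proof}

\begin{pr}\label{phigh}
For $j\ge2$ the inclusion $z^j(k;A)\subset z^j(k)$ is a quasi-isomorphism.
\end{pr}
\begin{proof}
By Remark \ref{rperf}(1) we may assume that $k$ is perfect. It suffices to prove that $\z/\z_A$ is negligible.

By Merkurjev's theorem, $A$ is Brauer equivalent to a product $Q_1\otimes\dots\otimes Q_m$ of quaternion algebras. Let $C_i$ be their conics, and put
$$P_i=(\z/\z_A)\otimes M(C_1\times\dots\times C_i),\qquad 0\le i\le m.$$
For any connected $U$ the function field of $C_1\times\dots\times C_m\times U$ splits $A$. So $P_m$ is negligible by Lemma \ref{lneg}(2) and Proposition \ref{pkl}(2).

Assume that $P_i$ is negligible for some $i\ge1$. Put $P=P_{i-1}\otimes M(U)$ for a smooth projective $U$. For $j\ge2$ we have
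$$R\Gamma(k,P(j))\simeq R\Gamma(k,P\otimes\z_{Q_i}(j))\simeq R\Gamma(k,P(j+1)[3]).$$
The first equivalence holds by Lemma \ref{lneg}(1,3). The second one comes from the triangle in Proposition \ref{pkl}(3) and the assumption on $P_i$.

Iterating, we get $R\Gamma(k,P(j))\simeq R\Gamma(k,P(j+n)[3n])$ for all $n\ge0$. The tensor product is right exact for the homotopy $t$-structure, so $P(j+n)[j+n]$ is connective. Thus $R\Gamma(k,P(j))$ is $(2n-j)$-connective for every $n$, and it vanishes. Hence $P_{i-1}$ is negligible, and we conclude by descending induction.
\end{proof}

\subsection{The failure of \'etale descent}\label{sdef}

Extending scalars, we regard $K^{(j)}$ and $Z^j$ as presheaves on finite \'etale $k$-algebras. Put $H(k)=H^3(k,\q_2/\z_2(2))$. This group is $2$-divisible, since $H^4(k,\z/2)=0$.

\begin{coro}\label{cdef}
We have $\Phi(K^{(2)})(k)\simeq\Phi(Z^2)(k)\simeq H(k)[-1]$.
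\end{coro}
\begin{proof}
The inclusion $Z^j\subset z^j$ is an equality on stalks. So Proposition \ref{phigh} gives $\Phi(Z^j)(k)\simeq\Phi(z^j)(k)$ for $j\ge2$. By \S\ref{set}, the latter is $H(k)[-1]$ for $j=2$ and is zero for $j\ge3$.

Hence $\Phi(K^{(3)})(k)\simeq \Phi(K^{(j)})(k)$ for all $j\ge3$. The right hand side is $(j-5)$-connective, so $\Phi(K^{(3)})(k)=0$.
\end{proof}

\section{The homotopy limit theorem for algebras with involution}\label{shlp}

In \S\ref{sgw} we recall the homotopy limit theorem for schemes. In \S\ref{salg} we deduce it for algebras of period $2$.

\subsection{Hermitian $K$-theory: reminder}\label{sgw}

We use the spectra $GW$, $\LL$, and $K$ of $F$-linear dg categories with weak equivalences and duality. We need the following facts from \S\S6--7 of \cite{sch}.

The group $\pi_n\LL$ is Balmer's Witt group $W^{-n}$. There are natural maps $GW\to K^h$ and $\Xi:\LL\to K^t$, and they have the same fibre. Shifting the duality by $n$ smashes $K$ with the virtual representation sphere $S^{n-n\,\sgn}$, and it shifts $\LL$ and $K^t$ by $n$. Both $\LL$ and $K^t$ convert exact sequences of categories with duality into fibre sequences. Both vanish on a category that has a semi-orthogonal decomposition into two subcategories interchanged by the duality.

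Let $X$ be a smooth projective $F$-scheme, with the duality given by any shifted line bundle. The main theorem of \cite{bkso} says that $GW(X)\to K(X)^h$ is a $2$-adic equivalence. So the same is true for $\Xi$. Now $K(X)^t$ is $2$-complete since $K(X)$ is connective, and $\LL(X)$ is $2$-complete since $W(F)$ is killed by a power of $2$. Hence $\Xi$ is an equivalence for $X$.

\subsection{From schemes to algebras}\label{salg}

\begin{pr}\label{phlp}
Let $D$ be a division algebra of period at most $2$ with an involution $\tau$ of either kind. Let $F$ be the field of $\tau$-invariant central elements.

1. The maps $\LL(D)\to K(D)^t$ and $GW(D)\to K(D)^h$ are equivalences.

2. We have $\pi_nK(D)^t=0$ for odd $n$. The groups $\pi_0K(D)^t$ and $\pi_2K(D)^t$ are the Witt groups of hermitian and of skew-hermitian forms, respectively. Their maps to the corresponding homotopy groups $\z/2$ of $K_0(D)^t$ are given by the rank.

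3. We have $\pi_{-1}(K^{(1)})^t=0$, and $\pi_0(K^{(1)})^t$ is the Witt group $W^{ev}(D,\tau)$ of hermitian forms of even rank. If $\tau$ is unitary, then also $\pi_1(K^{(1)})^t=0$.
\end{pr}
\begin{proof}
1. Let $R$ be a separable $F$-algebra with an $F$-linear involution. Denote by $\mathcal P(X,R)$ the category of strictly perfect complexes of $R\otimes \oo_X$-modules. We call $R$ {\it good} if $\Xi$ is an equivalence for $\mathcal P(X,R)$, for every smooth projective $X$ and the duality given by any shifted line bundle on $X$. By \S\ref{sgw}, the algebra $F$ is good. Assume that $R$ is good.

First let $Q$ be a quaternion algebra with its canonical involution. We claim that $R\otimes Q$ is good. Let $C$ be the conic of $Q$, and let
$$0\to\omega_C\to\ee\to\oo_C\to0$$
be the non-split extension. Geometrically $\ee$ is $\oo(-1)^2$, and $\operatorname{End}\ee\cong Q$. The pair $(\ee,\oo_C)$ gives the usual semi-orthogonal decomposition of $\mathcal P(X\times C,R)$ into $\mathcal P(X,R\otimes Q)$ and $\mathcal P(X,R)$.

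Twist the duality on $X\times C$ by $\omega_C$. The pairing $\ee\otimes\ee\to\Lambda^2\ee=\omega_C$ is adjoint to the canonical involution. So the first subcategory is stable under the duality, and the induced duality is the standard one up to an even shift.

The extension class $\oo_C\to\omega_C[1]$ is symmetric up to a sign. Its cone is $\ee[1]$, so it is invertible modulo the first subcategory. As $2$ is invertible, it is represented by a strictly symmetric or skew-symmetric form on a resolution of $\oo_C$. Tensoring with this form identifies the quotient category with $\mathcal P(X,R)$, equipped with a shifted duality. Thus $\Xi$ is an equivalence for the whole category and for the quotient, and so also for the subcategory. This proves the claim. (Exact sequences of this type for Witt groups of quadrics can be found in \cite{xie}.)

Next let $L/F$ be a quadratic extension with its involution $\iota$. We claim that $R\otimes L$ is good. Let $S$ be the Weil restriction of $\mathbb P^1_L$, so that $S_L=\mathbb P^1\times\mathbb P^1$. Put $\mathcal M=\oo_S(-1,-1)$, and let $\ee'$ be the direct image of $\oo(-1,0)$ from $S_L$. Then $\operatorname{End}\ee'=L$. The triple $(\mathcal M,\ee',\oo_S)$ gives a semi-orthogonal decomposition of $\mathcal P(X\times S,R)$ whose middle term is $\mathcal P(X,R\otimes L)$.

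Twist the duality by $\mathcal M$. The norm form $\ee'\otimes\ee'\to\mathcal M$ is non-degenerate and adjoint to $\iota$. So the middle term is stable and carries the required duality. The two outer terms give a semi-orthogonal decomposition of the quotient, and the duality interchanges them. Hence $\LL$ and $K^t$ vanish on the quotient. This proves the second claim.

Now if $\tau$ is of the first kind, then $D$ is Brauer equivalent to a product of quaternion $F$-algebras. If $\tau$ is unitary, then the corestriction of $[D]\in H^2(L,\z/2)$ vanishes. So $[D]$ comes from $H^2(F,\z/2)$, and $D$ is Brauer equivalent to such a product tensored with $L$. In both cases hermitian Morita equivalence identifies the category of $D$-modules with that of modules over a good algebra, up to the sign of the duality. A change of sign is a shift by $2$, so the assertion follows.

2. This follows from assertion 1, since the odd Witt groups of an abelian category with duality vanish (Proposition 5.2 of \cite{bw}).

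3. Apply the Tate construction to $K^{(1)}\to K(D)\to K_0(D)$. The homotopy groups of $K_0(D)^t$ are $\z/2$ in even degrees and $0$ in odd ones. There is always a hermitian form of rank one. In the unitary case there is also a skew-hermitian one. It remains to apply assertion 2.
\end{proof}

\section{The vanishing of Whitehead groups}\label{smain}

In \S\ref{sone} we compute the layer of weight one. The unitary case is treated in \S\ref{suni}, and the symplectic one in \S\ref{sspin}.

\subsection{The layer of weight one}\label{sone}

\begin{pr}\label{pone}
Let $D$ be a central division $k$-algebra of period at most $2$. Then $SK_1(D)=1$ and $z^1(k;D)\simeq K_1(D)[1]$.
\end{pr}
\begin{proof}
Choose an involution of the first kind on $D$. Then $C_2$ acts on the presheaves $K^{(j)}$, and it acts on $Z^1$ by the sign (Lemma \ref{lequi}). Below we evaluate all presheaves at $k$.

Put $\Theta=\Phi(Z^1)_{\ge1}$. Since $(Z^1)^+\simeq R\Gamma_{\et}(k,\mathbb G_m)[1]$, we have $\pi_1\Theta=SK_1(D)$ and $\pi_i\Theta=\pi_iZ^1$ for $i\ge2$. We have to prove that $\Theta=0$. Each $\pi_i\Theta$ is a quotient of $\pi_{i+1}(z^1(k)/Z^1)$. So it is killed by $\ind D$, which is a power of $2$.

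By Corollary \ref{cdef}, the spectrum $\Phi(K^{(2)})$ is concentrated in degree $-1$. Hence $\Phi(K^{(1)})_{\ge1}\to\Theta$ is an equivariant equivalence. So the natural map $\Theta\to Z^1$ factors equivariantly through $K^{(1)}$. By Proposition \ref{phlp}(3), the induced map
\begin{equation}\label{ezero}
\pi_{-1}\Theta^t\to\pi_{-1}(Z^1)^t
\end{equation}
is zero.

On the other hand, there is a triangle of complexes with the sign action
$$\Theta\to Z^1\to(\nrd D^*)[1].$$
Any complex of abelian groups is quasi-isomorphic to the sum of its shifted homology groups, and such a decomposition may be tensored with $\sgn$. In particular, $K_1(D)[1]\otimes\sgn$ is an equivariant summand of $Z^1$. By Lemma \ref{ltate}(2), the restriction of $\pi_0(Z^1)^t\to\pi_0((\nrd D^*)[1])^t$ to this summand is the surjection $K_1(D)/2\to(\nrd D^*)/2$. Therefore (\ref{ezero}) is injective, and $\pi_{-1}\Theta^t=0$.

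Each $(\pi_i\Theta)[i]\otimes\sgn$ is an equivariant summand of $\Theta$. So Lemma \ref{ltate}(2) shows that $\pi_i\Theta$ has no $2$-torsion for odd $i$, and that it is $2$-divisible for even $i$. As it is killed by a power of $2$, it vanishes in both cases.
\end{proof}

\subsection{Unitary involutions}\label{suni}

\begin{theo}\label{tuni}
Let $L/F$ be a quadratic extension, where $\operatorname{char}F\neq2$ and $\cd_2F\le3$. Let $D$ be a central division $L$-algebra of period at most $2$ with a unitary $L/F$-involution $\tau$. Consider $N=\nrd D^*\subset L^*$ as a module over $\Gamma=\operatorname{Gal}(L/F)$.

I. There is an exact sequence
$$0\to \hat H^{-1}(\Gamma,N)\to K_2(F)/N_{L/F}K_2(L)\to W^{ev}(D,\tau)\stackrel{\delta}{\to}\hat H^0(\Gamma,N)\to0.$$

II. $SK_1U(D)=1$.
\end{theo}
\begin{proof}
I. We let $C_2$ act on the tower by means of $\tau$, and compute the Tate spectra of the layers. Note that $\cd_2L\le3$.

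Let $j\ge2$, and let $P=z^j(L)[-2j]$ with its Galois action. By Lemma \ref{lequi} and Proposition \ref{phigh} we have $Z^j\simeq P[2j]\otimes\sgn^{\otimes j}$. The cone of $P\to R\Gamma_{\et}(L,\z(j))$ lies in cohomological degrees at least $j+2$. Hence
$$H^n(P^h)=H^n_{\et}(F,\z(j))\quad\text{for } n\le j+1.$$
This group is $K_j^M(F)$ for $n=j$ and is zero for $n=j+1$. The complex $P_h$ lies in cohomological degrees at most $j$. So we get
$$\hat H^{j+1}(C_2,P)=0,\qquad \hat H^{j}(C_2,P)=K_j^M(F)/N_{L/F}K^M_j(L).$$
By Lemma \ref{ltate}(1), the first of these groups is $\pi_n(Z^j)^t$ for odd $n$, and the second one is $\pi_n(Z^j)^t$ for even $n$.

The second group is the cokernel of the corestriction on $H^j(-,\z/2)$. It embeds into $H^{j+1}(F,\z/2)$, so it vanishes for $j\ge3$. Now Lemma \ref{ltate}(3) gives $(K^{(3)})^t=0$, and thus $(K^{(2)})^t\simeq(Z^2)^t$.

By Proposition \ref{pone} applied over $L$, we have $Z^1\simeq K_1(D)[1]$ and $K_1(D)\cong N$. The duality sends the class of $a\in D^*$ to that of $\tau(a)^{-1}$. Hence $\pi_0(Z^1)^t=\hat H^0(\Gamma,N)$ and $\pi_1(Z^1)^t=\hat H^{-1}(\Gamma,N)$.

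The sequence in question is now a part of the homotopy sequence of
$$(Z^2)^t\to(K^{(1)})^t\to(Z^1)^t;$$
see Proposition \ref{phlp}(3).

II. The map $\delta$ is defined by $\Xi$ and the truncation $K(D)_{\ge1}\to K_1(D)[1]$. The same definition applies to the ring $R=F[x,x^{-1}]$ with the trivial involution, since $K_0(R)=\z$. It is natural for homomorphisms $R\to D$ that respect the involutions.

Let $s\in D^*$ be symmetric. The form $\langle s,\pm1\rangle$ is the image of $\langle x,\pm1\rangle$ under $x\mapsto s$. Since $K_1(R)=F^*\times x^{\z}$, the class $\delta\langle s,\pm1\rangle$ is represented by the reduced norm of an element of $F^*s^{\z}\subset\Sigma(D)$. Hermitian forms are diagonalizable, so the forms $\langle s,\pm1\rangle$ generate $W^{ev}(D,\tau)$. Moreover, $N_{L/F}(\nrd b)=\nrd(b\tau(b))$ lies in $\nrd\Sigma(D)$ for any $b\in D^*$. Therefore the surjectivity of $\delta$ yields
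$$N\cap F^*=\nrd\Sigma(D).$$

So any $a\in D^*$ with $\nrd a\in F^*$ is the product of an element of $\Sigma(D)$ and an element of reduced norm $1$. The latter lies in $[D^*,D^*]\subset\Sigma(D)$ by Proposition \ref{pone}.
\end{proof}

\subsection{Symplectic involutions and pfaffian norms}\label{sspin}

The reduced norm of a symmetric element determines its pfaffian norm only up to a sign, and this sign matters for spinor groups. So here we need a finer invariant than $\delta$. We will obtain it from the simple connectedness of symplectic $K$-theory.

\begin{theo}\label{tspin}
Assume that $\operatorname{char}F\neq2$ and $\cd_2F\le3$. Let $D$ be a central division $F$-algebra with a symplectic involution $\tau$.

I. If $y\in F^*$ and $y^2\in\nrd D^*$, then $y$ is a product of pfaffian norms of symmetric elements.

II. $K_1\spin(D)=1$.
\end{theo}
\begin{proof}
I. {\it Step 1: a secondary invariant.} Let $R$ be a central simple algebra of period at most $2$ with a symplectic involution, over a finite separable extension $E$ of $F$. Consider the following presheaves with $C_2$-action on finite \'etale $F$-algebras:
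$$\bK_R=K(R\otimes_F-)_{\ge1},\qquad \bN_R=K_1(R\otimes_F-)[1].$$
The reduced norm identifies $\bN_R^+$ with $R\Gamma_{\et}(E\otimes_F-,\mathbb G_m)[1]$. By Hilbert's Theorem 90 we have $\pi_0\Phi(\bN_R)(F)=E^*/\nrd R^*$.

By Proposition \ref{phlp}(1) and Morita equivalence, $\pi_0\bK_R^h$ is the kernel of $GW_0\to K_0$, and $\pi_1\bK_R^h=GW_1$. Over a separably closed field our forms are Morita equivalent to alternating ones. These are classified by their rank, and the stable symplectic group is perfect. So the stalks of $\pi_0\bK_R^h$ and of $\pi_1\bK_R^h$ vanish.

On the other hand, $((\bN_R^+)^h)_{\ge0}$ is a sheaf of connective spectra with no homotopy above degree $1$. Hence the space of maps
$$(\bK_R^h)_{\ge0}\to((\bN_R^+)^h)_{\ge0}$$
is contractible. Thus $(\bK_R^h)_{\ge0}\to\bN_R^h$ lifts canonically to $\Phi(\bN_R)^h$. We obtain a homomorphism
$$\pf_R:\ \pi_0\bK_R^h(F)\to\pi_0\Phi(\bN_R)^h(F)\to E^*/\nrd R^*.$$
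The same contractibility shows that it is natural for homomorphisms of $F$-algebras with involution of this sort.

{\it Step 2: the image of $\pf_D$ contains all elements of order $2$.} We omit the index $D$. By Proposition \ref{pone}, applied over all finite separable extensions of $F$, the map $\bK\to\bN$ is the map $K^{(1)}\to Z^1$. So its fibre is $K^{(2)}$, and $\Phi(\bN)$ has no homotopy in positive degrees. As $C_2$ acts on $\bN$ by the sign, $(\Phi(\bN)^h(F))_{\ge0}$ is the discrete group $Y$ of elements of order at most $2$ in $F^*/\nrd D^*$.

By Corollary \ref{cdef}, the presheaf $\Phi(\bK)$ has no homotopy in positive degrees either. Homotopy fixed points commute with filtered colimits of spectra with this property. Hence the stalk of $\Phi(\bK)^h$ is zero, and $(\bK^+)^h$ has the same stalk as $\bK^h$. So the map $((\bK^+)^h)_{\ge0}\to((\bN^+)^h)_{\ge0}$ also has a unique null-homotopy, and it restricts to the one used in Step 1.

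Consider the homotopy pullback
$$\Pi=\bK^+(F)\times_{\bN^+(F)}\bN(F).$$
The null-homotopy gives a decomposition $\pi_0\Pi^h\cong\pi_0(\bK^+(F)^h)\oplus Y$. Let $p:\pi_0\Pi^h\to Y$ be the projection. It is surjective, and its composite with $\pi_0\bK(F)^h\to\pi_0\Pi^h$ is $\pf$.

By Corollary \ref{cdef} there is an equivariant fibre sequence
$$\bK(F)\to\Pi\to H(F).$$
The action on $H(F)$ is trivial, since it is trivial on $Z^2$. As $\bK(F)$ is $1$-connective, we have $\pi_0\Pi=H(F)$. So a class in $\pi_0\Pi^h$ comes from $\bK(F)^h$ if it is killed by the forgetful map $u:\pi_0\Pi^h\to\pi_0\Pi$.

Let $\nu:\pi_0\Pi\to\pi_0\Pi^h$ be the norm map. Then $u\nu=2$. Also $p\nu=0$, because $H(F)$ is $2$-divisible and $Y$ is killed by $2$. For a given $y\in Y$ choose $w$ with $p(w)=y$, and choose $\theta\in H(F)$ with $2\theta=u(w)$. Then $w-\nu(\theta)$ comes from $\bK(F)^h$, and $p(w-\nu(\theta))=y$.

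{\it Step 3: the image of $\pf_D$ consists of products of pfaffian norms.} The group $\pi_0\bK_D^h(F)$ of virtual forms of rank zero is generated by the classes $\langle s\rangle-\langle1\rangle$, where $s\in D^*$ is symmetric.

Let $E\ni s$ be a maximal subfield of $D$ among those consisting of symmetric elements, and let $Q$ be its centralizer. The restriction of $\tau$ to $Q$ is symplectic (Proposition 4.12 of \cite{kmrt}). By maximality its only symmetric elements are those of $E$. Hence $Q$ is a quaternion algebra over $E$, and $\prd$ restricts to $N_{E/F}$ on $E$.

The class $\langle s\rangle-\langle1\rangle$ comes from $Q$. The map $E^*/\nrd Q^*\to F^*/\nrd D^*$ induced by $Q\subset D$ is $N_{E/F}$. By naturality, $\pf_D(\langle s\rangle-\langle1\rangle)$ is represented by an element of $\prd(E^*)$.

Steps 2 and 3 prove the assertion modulo $\nrd D^*$. This suffices, since $\nrd a=\prd(a\tau(a))$.

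II. If $\nrd a=y^2$, write $y=\prod\prd(s_i)$. Then $a(\prod s_i)^{-1}$ has reduced norm $1$. It lies in $[D^*,D^*]$ by Proposition \ref{pone}.
\end{proof}

\section{The Kneser--Tits problem; concluding remarks}\label{skt}

In \S\ref{sgroups} we translate our theorems into statements on algebraic groups. In \S\ref{srem} we indicate where our assumptions were used.

\subsection{Applications to simply connected groups}\label{sgroups}

\begin{coro}\label{ckt}
Assume that $\operatorname{char}F\neq2$ and $\cd_2F\le3$. Let $G$ be an absolutely almost simple simply connected $F$-group.

1. If $G$ is $SL_1(B)$ or $SU(B,\tau)$ and the period of $B$ is at most $2$, then $G(F)/R=1$. If $G$ is also isotropic, then $W(F,G)=1$.

2. If $G$ is isotropic of type $D$, then $W(F,G)=1$.
\end{coro}
\begin{proof}
For isotropic $G$ we have $W(F,G)=G(F)/R$ by Th\'eor\`eme 7.2 of \cite{gil}.

1. Let $D$ be the division algebra underlying $B$. In the inner case $G(F)/R=SK_1(D)$ by a theorem of Voskresenskii (see \cite{gil}). In the outer case $G(F)/R\cong SK_1U(D)$ by \cite{cm}. So we apply Proposition \ref{pone} and Theorem \ref{tuni}(II).

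2. The assertion is known over any field for spinor groups of quadratic forms (see \cite{gil}) and for trialitarian groups \cite{pra}. So let $G=\spin(h)$, where $h$ is an isotropic skew-hermitian form over a division algebra $D\ne F$ with a symplectic involution. In particular, $F$ is infinite.

Write $h$ as the orthogonal sum of a hyperbolic plane and a form $h_0$. Then $GL_1(D)\times SO(h_0)$ is a Levi subgroup of a proper parabolic subgroup of $SO(h)$. Let $M$ be its preimage in $G$. The group $M(F)$ surjects onto $W(F,G)$, so it suffices to prove that all its elements are $R$-equivalent to $1$.

The preimage of $GL_1(D)$ is $M_0=\{(a,y):\ \nrd a=y^2\}$. By Theorem \ref{tspin}(I) and Proposition \ref{pone}, the group $M_0(F)$ is generated by the elements $(s,\prd s)$ with $s$ symmetric and the elements $([a,b],1)$. Both families are parametrized by open subsets of affine spaces and contain $1$. So their members are $R$-equivalent to $1$.

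It remains to lift every element of $SO(h_0)(F)$ to an element of $M(F)$ that is $R$-equivalent to $1$. For a general $x$ in the Lie algebra of $SO(h_0)$ put $c(x)=(1+x)(1-x)^{-1}$. Regard $1-x$ as a matrix over $D$, and let $a(x)\in D^*$ be the product of the pivots in its Gaussian elimination. Both maps are regular on an open neighbourhood $U$ of $0$. We have $a(0)=1$ and $\nrd a(x)=\nrd(1-x)$.

The pullback of $\spin(h_0)\to SO(h_0)$ along $c$ is the cover $y^2=\nrd(1-x)$. Indeed, over a separable closure this is the classical formula for the spinor norm of a Cayley transform, and both covers have a rational point over $x=0$. The pullback of $M_0\to GL_1(D)$ along $a$ is the same cover. Hence $(a,c):U\to GL_1(D)\times SO(h_0)$ lifts to a morphism $U\to M$ that sends $0$ to $1$.

Thus every element of $c(U(F))$ has a lift of the required sort. Finally, $c$ is an open embedding and $U(F)$ is dense in $U$. So any element of $SO(h_0)(F)$ is a product of two elements of $c(U(F))$.
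\end{proof}

\subsection{On the assumptions}\label{srem}

\begin{rema}
1. Isotropic simply connected groups of types $B$ and $C$ have trivial Whitehead groups over any field. So over our fields the only classical groups for which Corollary \ref{ckt} leaves the Kneser--Tits problem open are those of type $A$ and period greater than $2$.

2. The bound on the dimension enters through Lemma \ref{lneg}(3), Corollary \ref{cdef}, and the vanishing of $H^4(F,\z/2)$. Without it, $\Phi(z^3)(k)$ contains $H^4(k,\q_2/\z_2(3))$ in degree $0$, and this can obstruct the lifting of $\Theta$ in the proof of Proposition \ref{pone}. Platonov's biquaternion examples show that this proposition fails in dimension $4$.

3. The proof of Proposition \ref{pone} needs an involution of the first kind. This is the main reason why Theorem \ref{tuni} is restricted to period $2$, although unitary involutions exist on algebras of any period.
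\end{rema}

\end{document}
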